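\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\NA}{\mathcal{NA}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\dlog}{d\!\log}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
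\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notations}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\title{Every quantum trace comes from a triangulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bonahon--Wong quantum trace, and the non-abelianization map that it quantizes, are the only maps of their kind. Consider a relative $\SL_2$ character variety of a closed surface with punctures, of dimension at least four and with non-resonant peripheral traces. We show that every birational morphism from an algebraic torus to this variety is the non-abelianization map of an ideal triangulation, and that its open tori are in bijection with the tagged triangulations. We deduce that, at odd roots of unity, every birational embedding of the corresponding skein algebra into a quantum torus is a quantum trace. For generic parameters, birationality is automatic: every algebra morphism from the skein algebra with fixed peripheral values to the balanced Chekhov--Fock algebra with the same values is a quantum trace.
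\end{abstract}

\maketitle

\section{Introduction}

\par \textbf{Quantum traces, non-abelianization maps and torus charts}
\vspace{3mm}

Let $\bS=(\Sigma,\cP)$ be a closed connected oriented surface of genus $g$ with a set $\cP$ of $s\geq 1$ punctures. We write $n:=6g-6+2s$ and assume throughout that $n\geq 4$. This leaves out only the once-punctured torus and the spheres with at most four punctures.

Much of what is known about the Kauffman bracket skein algebra $\cS_\omega(\bS)$ rests on the \textit{quantum trace} of Bonahon and Wong \cite{BW11}. It depends on an ideal triangulation $\Delta$ and embeds $\cS_\omega(\bS)$ in a quantum torus, the balanced Chekhov--Fock algebra $\cZ_\omega(\Delta)$. Korinman and Quesney \cite{KQ} identified this quantum torus with an abelian skein algebra of a branched double cover. They showed that the classical limit of the quantum trace is a birational symplectic morphism from a torus to the relative $\SL_2$ character variety. This \textit{non-abelianization map} refines the shear coordinates \cite{FG06} and is an algebraic version of the construction in \cite{GMN,HN}.

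All these maps start from a triangulation, and one would like to know whether they have to. The last section of \cite{KQ} proposes to look for quantum traces attached to pants decompositions. Such decompositions have since produced an embedding of the skein algebra into a localized quantum torus \cite{DS}, and an embedding of an associated graded algebra into a quantum torus \cite{BKL}. The unpunctured surface of genus two has a cluster realization of the exceptional type $X_7$ \cite{X7}, so Laurent coordinates can have other sources than triangulations. The uniqueness statement in \cite{BW11} does not address the question, since it concerns state sums over a triangulation that is given in advance.

In the classical limit this is an instance of a general problem. Gross, Hacking and Keel describe cluster varieties as log Calabi--Yau varieties glued from tori \cite{GHK,HK}, and it is natural to ask whether this atlas can be recovered from the variety. Zhou found a cluster variety with two inequivalent cluster structures \cite{Zhou}. We know of no earlier determination of all the open tori in a character variety of dimension greater than two.

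\vspace{5mm}
\par \textbf{Main results of the paper}
\vspace{3mm}

Let $\gamma_p$ be the peripheral loop around $p\in\cP$. Given a coloring $c:\cP\to\C$, write $c(p)=\mu_p+\mu_p^{-1}$. We call $c$ \textit{non-resonant} if $c(p)\neq\pm2$ for all $p$ and $\prod_p\mu_p^{\pm1}\neq1$ for every choice of signs. The second condition says that every representation $\rho$ of the fundamental group with $\operatorname{tr}\rho(\gamma_p)=c(p)$ is irreducible. The relative character variety $X=\mathcal X_{\SL_2}(\bS,c)$ is then a smooth irreducible affine symplectic variety of dimension $n$.

A \textit{tagged arc} $a$ is an ideal arc together with a choice of eigenvalue $\mu_p^{\pm1}$ at each end (Definition \ref{def_tagged}). It defines a divisor $D_a\subset X$, on which the two chosen eigenlines agree under parallel transport along $a$.

\begin{theorem}\label{theorem1}
Let $c$ be non-resonant.
\begin{enumerate}
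\item Every birational morphism from an algebraic torus to $X$ is an open embedding. Up to an isomorphism of its source, it is the non-abelianization map of an ideal triangulation, for some choice of eigenvalues at the punctures.
\item The assignment $\mathcal A\mapsto X\setminus\bigcup_{a\in\mathcal A}D_a$ is a bijection from the set of tagged triangulations of $\bS$ to the set of open subsets of $X$ isomorphic to $(\C^*)^n$.
\end{enumerate}
\end{theorem}

The shear atlas is therefore intrinsic to the algebraic variety $X$. The divisors that can lie at the boundary of an open torus, and the ways in which they can occur together, recover the tagged arc complex of Fomin, Shapiro and Thurston \cite{FST}.

\begin{corollary}\label{corollary1}
If $s\geq2$, any two open tori of $X$ are related by a sequence of flips. If $s=1$, the open tori form exactly two classes under flips, and two tori from different classes have no boundary divisor in common.
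\end{corollary}

We now turn to skein algebras. For $h=(h_p)_p\in(\C^*)^{\cP}$, let $\cS_\omega(\bS,h)$ be the quotient of $\cS_\omega(\bS)$ by the relations $\gamma_p=h_p+h_p^{-1}$. Let $\cZ_\omega(\Delta,h)$ be the quotient of $\cZ_\omega(\Delta)$ in which the central puncture monomials $H_p$ are set equal to $h_p$. The Bonahon--Wong map descends to
$$\Tr_\omega^{\Delta,h}:\cS_\omega(\bS,h)\to\cZ_\omega(\Delta,h).$$
We say that a morphism with source $\cS_\omega(\bS,h)$ \textit{is a quantum trace} if it equals $\psi\circ\Tr_\omega^{\Delta,h'}$, where $\Delta$ is an ideal triangulation, $h'_p=h_p^{\pm1}$ for all $p$, and $\psi$ is an isomorphism of algebras.

For a lattice $\E$ with a skew-symmetric integral form, the quantum torus $\cT_\omega(\E)$ has basis $[k]$, $k\in\E$, and product $[k][l]=\omega^{(k,l)}[k+l]$. We write $\Pf(\E)$ for the absolute value of the Pfaffian of the form. The algebra $\cZ_\omega(\Delta,h)$ is the quantum torus of a lattice $\E_\Delta$ of rank $n$, whose Pfaffian depends only on $\bS$.

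\begin{theorem}\label{theorem2}
Let $\omega$ be a root of unity of odd order $N>1$, and suppose that the coloring associated to $(h_p^N)_p$ in Section \ref{sec_recall} is non-resonant. Every embedding of $\cS_\omega(\bS,h)$ into a quantum torus $\cT_\omega(\E)$ that induces an isomorphism of the division algebras of fractions is a quantum trace.
\end{theorem}

For generic parameters, no assumption on the morphism is needed.

\begin{theorem}\label{theorem3}
Suppose that $\omega$ and the $h_p$ are algebraically independent over $\Q$. Let $\E$ be a non-degenerate lattice of rank $n$, and let $\phi:\cS_\omega(\bS,h)\to\cT_\omega(\E)$ be any morphism of algebras. Then $\Pf(\E)$ divides $\Pf(\E_\Delta)$, and if the two are equal then $\phi$ is a quantum trace.

In particular, for any triangulation $\Delta_0$, every algebra morphism $\cS_\omega(\bS,h)\to\cZ_\omega(\Delta_0,h)$ is a quantum trace.
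\end{theorem}

The proof of Theorem \ref{theorem1} finds the triangulation at the boundary of the torus. Each boundary divisor is swept out by affine lines that avoid the other boundary divisors. An affine line in $X$ gives an action of the fundamental group on a tree, which leaves a short list of candidate divisors. The twist flows rule out all of them except the $D_a$, and a line in $D_a$ meets $D_b$ as soon as $a$ and $b$ are incompatible.

Several ingredients come from earlier work. The local model in Lemma \ref{lemma_model} is the elementary transformation of \cite{GHK}. Lemma \ref{lemma_lines} is due to Whang \cite{Whang}; we include a short proof. The use of measured laminations as valuations in Proposition \ref{prop_degree} follows Fock--Goncharov \cite{FG07} and March\'e--Simon \cite{MS}, and the tropicalization of a map preserving a logarithmic volume form is studied in dimension two in \cite{DL}. Our passage from generic parameters to centers at roots of unity imitates the reduction modulo $p$ of endomorphisms of Weyl algebras \cite{Tsuchimoto,BK}.

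\vspace{5mm}
\par \textbf{Organisation of the paper}
\vspace{3mm}

In Section 2 we recall the non-abelianization map and study the divisors of $X$ that contain affine lines. In Section 3 we prove Theorem \ref{theorem1} and Corollary \ref{corollary1}, and compute the degree of a dominant morphism from a torus. In Section 4 we deduce Theorems \ref{theorem2} and \ref{theorem3}. Section 5 lists the cases that remain open.

\begin{notation}
We set $r:=n/2$. The Kauffman parameter is $\omega^{-2}$. A \textit{curve} is a simple closed curve that is neither null-homotopic nor peripheral, and $\tau_\gamma$ is its trace function. Ideal triangulations may have self-folded triangles. A pair of pants is always incompressible and may have punctures in place of boundary curves.
\end{notation}

\section{Divisors and affine lines in relative character varieties}

Throughout Sections 2 and 3, the coloring $c$ is non-resonant.

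\subsection{The non-abelianization map}\label{sec_recall}

We recall what we need from \cite{BW11,BW17,KQ}. The algebra $\cZ_\omega(\Delta)$ is the quantum torus of the lattice $K_\Delta$ of balanced integer weights on the edges of $\Delta$, with the Weil--Petersson form. The kernel of this form is freely generated by the exponents of the monomials $H_p$, and $\E_\Delta$ is the quotient of $K_\Delta$ by this kernel. Its Pfaffian is a power of $2$ that depends only on $(g,s)$.

At $\omega=+1$, the quantum trace of a curve $\gamma$ in minimal position with $\Delta$ is a state sum. A state $\sigma$ assigns a sign to each point of $\gamma\cap\Delta$, and $k_\sigma(e)$ is the sum of the signs on the edge $e$. Each segment of $\gamma$ in a triangle is oriented according to whether it turns left or right, and $\sigma$ is admissible if no segment goes from $-$ to $+$. Then
\begin{equation}\label{eq_statesum}
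\Tr^\Delta_{+1}(\gamma)=\sum_{\sigma\ \mathrm{admissible}}[k_\sigma].
\end{equation}

Fix a spin structure. It identifies $\cS_{+1}(\bS)$ with the algebra of functions on the character variety, each simple loop going to plus or minus its trace function. Let $\varepsilon_p$ be the sign for $\gamma_p$. The coloring \textit{associated to} $h$ is $c(p)=\varepsilon_p(h_p+h_p^{-1})$, so that $\cS_{+1}(\bS,h)=\cO(X)$. The torus $T_{\Delta,h}:=\Spec\cZ_{+1}(\Delta,h)$ is the relative equivariant $\C^*$ character variety of \cite{KQ}, and the quantum trace defines
$$\NA_{\Delta,h}:T_{\Delta,h}\to X.$$
We use two properties of this map, taken from \cite[Theorem 1.4 and Section 3.3]{KQ}; see also \cite{FG06}.
\begin{enumerate}
\item[(NA1)] It is birational and symplectic. We normalize Goldman's form $\Omega$ so that the Poisson bracket on $T_{\Delta,h}$ is $\{[k],[l]\}=(k,l)[k+l]$.
\item[(NA2)] Every representation in its image is the holonomy of a surface pleated along $\Delta$. For a suitable orientation of the peripheral loops, the vertex at $p$ is the eigenline of eigenvalue $\varepsilon_ph_p$. In particular, the eigenlines at the two ends of each edge are distinct.
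\end{enumerate}
A symplectic morphism is \'etale, and an \'etale birational morphism is an open embedding. So we regard $T_{\Delta,h}$ as an open subset of $X$. Choosing a basis $y_1,\dots,y_n$ of its characters, we have
\begin{equation}\label{eq_log}
\Omega=\sum_{i<j}a_{ij}\,\dlog y_i\wedge\dlog y_j,\qquad a_{ij}\in\Q .
\end{equation}

Let $T$ be a torus with character lattice $M$. Each $v\in\Hom(M,\R)$ defines a degree function on $\C(T)$ by $\deg_v(\sum c_mx^m)=\max\{v(m):c_m\neq0\}$. We call $v$ \textit{irrational} if it is injective on $M$. In that case every non-zero rational function has a leading monomial $x^m$, and its logarithmic differential is $\dlog x^m$ plus terms of negative degree.

\begin{lemma}\label{lemma_log}
\begin{enumerate}
\item Let $f:T\to X$ be a dominant morphism from an $n$-dimensional torus. Then $f^*\Omega$ is a translation-invariant symplectic form with rational coefficients. In particular $f$ is \'etale, and it is an open embedding if it is birational.
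\item Let $S$ be a smooth variety and $\ell:\A^1\times S\to X$ a morphism. The direction of $\A^1$ lies in the kernel of $\ell^*\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq_log}, $\Omega$ has at most logarithmic poles on a normal crossing compactification of $X$. The same then holds for its pull-back to any smooth variety. The global logarithmic forms on a torus are the invariant ones, so $f^*\Omega$ is invariant. It is non-degenerate because $f$ is generically \'etale. If $x^{m_i}$ is the leading monomial of $f^*y_i$ for some irrational $v$, comparing the terms of degree zero gives $f^*\Omega=\sum a_{ij}\,\dlog x^{m_i}\wedge\dlog x^{m_j}$. This proves (1).

Since $\Omega^1_{\mathbb P^1}(\log\infty)$ has no non-zero section, every logarithmic form on $\A^1\times S$ is pulled back from $S$. This proves (2).
\end{proof}

\subsection{The fibration associated to a pants decomposition}

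Let $\cQ=\{\gamma_1,\dots,\gamma_r\}$ be a pants decomposition. Consider the map $\pi=(\tau_{\gamma_1},\dots,\tau_{\gamma_r}):X\to\C^r$, and denote by $x_1,\dots,x_r$ the coordinates on $\C^r$.

\begin{lemma}\label{lemma_flat}
Every fiber of $\pi$ is non-empty of pure dimension $r$. Hence each irreducible component of the preimage of an irreducible hypersurface dominates that hypersurface.
\end{lemma}

\begin{proof}
It suffices to show that $\cS_{+1}(\bS,h)$ is a free $\C[x_1,\dots,x_r]$-module. The multicurves without peripheral components form a basis of this algebra. Filter it by the total intersection number with $\cQ$, and let $(m_i,t_i)$ be the Dehn--Thurston coordinates.

If $m_i=0$, multiplication by $\gamma_i$ replaces $t_i\geq0$ by $t_i+1$. If $m_i>0$, resolving the $m_i$ crossings gives the sum of the two multicurves with twists $t_i\pm1$, plus terms of lower filtration. So each graded piece is a direct sum of tensor products of modules of two kinds: $\C[x_i]$, and $\C[\theta^{\pm1}]$ with $x_i$ acting as $\pm(\theta+\theta^{-1})$. These modules are free.
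\end{proof}

For a pair of pants $P$ with boundary traces $\alpha,\beta,\delta$, set
$$\kappa_P:=\alpha^2+\beta^2+\delta^2-\alpha\beta\delta-4.$$
If $\kappa_P\neq0$, there is a unique local system on $P$ with these traces. It is irreducible, and none of its boundary holonomies is central. If $\kappa_P=0$, every such local system is reducible, and its semisimplification $\chi\oplus\chi^{-1}$ is determined by the traces.

When $P$ belongs to the decomposition $\cQ$, the function $\kappa_P$ is a polynomial in the $x_i$. Its irreducible factors are as follows.
\begin{enumerate}
\item[(a)] If $P$ is bounded by three distinct curves, $\kappa_P$ is irreducible and involves three variables.
\item[(b)] If $P$ is bounded by $\gamma_i,\gamma_i,\gamma_j$, then $\kappa_P=(2-x_j)(x_i^2-2-x_j)$.
\item[(c)] If $P$ has one puncture $p$, it is bounded by two distinct curves, and $\kappa_P=x_i^2+x_j^2-c(p)x_ix_j+c(p)^2-4$ is irreducible.
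\item[(d)] If $P$ has two punctures $p,p'$, then $\kappa_P$ has the two distinct factors $x_i-\mu_p\mu_{p'}^{\pm1}-(\mu_p\mu_{p'}^{\pm1})^{-1}$.
\end{enumerate}
Note that $x_i\pm2$ can be one of these factors only when $\gamma_i$ is separating.

\begin{lemma}\label{lemma_coprime}
For two distinct pants $P,P'$ of a decomposition, $\kappa_P$ and $\kappa_{P'}$ are coprime.
\end{lemma}

\begin{proof}
The variables of a common factor correspond to curves that bound both $P$ and $P'$. Going through the list, the two pants must be of types (a,a), (b,b), (d,d), (c,c) or (b,d), and must make up the whole surface. The first three cases give an unpunctured surface or the four-punctured sphere, which are excluded. The last two give the twice-punctured torus with $\mu_p=\mu_{p'}^{\pm1}$, which is resonant.
\end{proof}

\subsection{The divisors associated to tagged arcs}

\begin{definition}[\cite{FST}]\label{def_tagged}
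An \textit{arc} is an isotopy class of simple arcs joining punctures, other than a loop bounding a disc with at most one puncture inside. A \textit{tagged arc} is an arc with a choice of \textit{tag} $\mu_p^{\pm1}$ at each end $p$, the two tags being equal if the arc is a loop. Two tagged arcs are \textit{compatible} in either of the following cases:
\begin{enumerate}
\item their underlying arcs are distinct and have disjoint interiors, and the tags agree at every common endpoint;
\item their underlying arcs coincide, and the tags agree at one end at least.
\end{enumerate}
A \textit{tagged triangulation} is a maximal set of pairwise compatible tagged arcs.
\end{definition}

A tag selects an eigenline of the peripheral holonomy. Let $D_a\subset X$ be the locus where the two eigenlines selected by $a$ are exchanged by parallel transport along $a$. It is locally defined by one equation. We write $\bar a$ for the tagged arc obtained by inverting both tags.

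A regular neighborhood $P_a$ of $a$ is a pair of pants, of type (c) if $a$ is a loop and of type (d) otherwise. Every pair of pants containing a puncture arises in this way from a unique arc. A local system lies in $D_a$ exactly when its restriction to $P_a$ has an invariant line with the peripheral eigenvalues prescribed by the tags.

\begin{proposition}\label{prop_components}
Let $Y\subset\C^r$ be an irreducible component of some $\{\kappa_P=0\}$, or a hyperplane $\{x_i=\pm2\}$ such that the two sides of $\gamma_i$ lie in different pants.
\begin{enumerate}
\item If $Y\subset\{\kappa_P=0\}$ for a pair of pants $P$ of $\cQ$ containing a puncture, then $\pi^{-1}(Y)=D_a\cup D_{\bar a}$ for a tagged arc $a$ with $P_a=P$. The sets $D_a$ and $D_{\bar a}$ are distinct irreducible divisors.
\item Otherwise $\pi^{-1}(Y)$ is irreducible.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x$ be a general point of $Y$. At most one coordinate of $x$ equals $\pm2$, and by Lemma \ref{lemma_coprime} at most one $\kappa_P$ vanishes at $x$. If $x_i=\pm2$, then one of the two pants adjacent to $\gamma_i$ carries an irreducible local system. So no point of $\pi^{-1}(x)$ has central holonomy along a curve of $\cQ$.

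Fix local systems on the pants with the traces $x$ and non-central boundary holonomies. To glue them, we choose along each $\gamma_i$ an element of a torsor $G_i$ under the centralizer of the holonomy. This centralizer is $\C^*$ if $x_i\neq\pm2$, and $\{\pm1\}\times\C$ otherwise. In the second case, the automorphism $-1$ of a pair of pants adjacent to $\gamma_i$ exchanges the two components of $G_i$. Hence the glued local systems form an irreducible subset of $X$. Since they are irreducible representations, the automorphism groups of the pieces act on $\prod_iG_i$ with finite stabilizers. The dimension of this subset is thus $r$ minus the dimension of the product of these groups.

If no $\kappa_P$ vanishes at $x$, the pieces are determined by $x$. The general fiber over $Y$ is then irreducible, and so is $\pi^{-1}(Y)$ by Lemma \ref{lemma_flat}.

Suppose now that $\kappa_P(x)=0$, with semisimplification $\chi\oplus\chi^{-1}$. Some boundary trace of $P$ differs from $\pm2$, so $\chi^2\neq1$ and the spaces $\mathrm H^1(P;\chi^{\pm2})$ are one-dimensional. There are therefore three local systems on $P$ with these traces: the split one, and two non-split ones, whose unique invariant lines have holonomy $\chi$ and $\chi^{-1}$ respectively.

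The split one has a one-dimensional automorphism group, so it contributes a set of dimension less than $r$. The non-split ones have automorphism group $\{\pm1\}$. Their boundary holonomies are non-central, since otherwise their monodromy would be generated by a single semisimple matrix up to sign. Each of them thus contributes one component of the fiber. By Lemma \ref{lemma_flat}, the components of $\pi^{-1}(Y)$ correspond to those of the double cover $\widetilde Y$ of $Y$ formed by the pairs $(x,\chi)$.

In case (a), the boundary values of $\chi$ range over the torus $\lambda_1\lambda_2\lambda_3=1$. In case (b) they are $(\lambda,\lambda^{-1},1)$ or $(\lambda,\lambda,\lambda^{-2})$, according to the factor. So $\widetilde Y$ is irreducible in these cases. In cases (c) and (d), $\widetilde Y$ has two components, distinguished by the value of $\chi$ at a puncture. They give $D_a$ and $D_{\bar a}$.
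\end{proof}

Every tagged arc occurs in (1). So all the $D_a$ are irreducible divisors, and different taggings of the same arc give different divisors.

\subsection{Affine lines}

\begin{lemma}[Whang \cite{Whang}]\label{lemma_lines}
The image of a non-constant morphism $\A^1\to X$ is contained in $\{\tau_\gamma=\pm2\}$ for some curve $\gamma$, or in $\{\kappa_P=0\}$ for some pair of pants $P$.
\end{lemma}

\begin{proof}
The space of representations is a $\mathrm{PGL}_2$-torsor over $X$, and such torsors are trivial over $\A^1$. So the morphism comes from a representation $\rho$ with values in $\SL_2(\C[t])$. By Nagao's theorem \cite[II.1.6]{Serre},
$$\SL_2(\C[t])=\SL_2(\C)*_{B(\C)}B(\C[t]),$$
where $B$ is the upper triangular subgroup. Let the fundamental group act on the tree of this amalgam. It has no global fixed vertex, because the morphism is non-constant and the representations are irreducible. Each $\rho(\gamma_p)$ has constant eigenvalues, so it is conjugate into $B(\C[t])$ and fixes a vertex.

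Choose an equivariant map from the universal cover to the tree, transverse to the midpoints of the edges, that sends each lift of a neighborhood of a puncture to a vertex. The preimage of the midpoints projects to a system of disjoint simple loops. We choose the map so that this system has as few components as possible, as in \cite{CS}. The system is then non-empty, it contains no null-homotopic or peripheral loop, and no complementary annulus has its two boundary circles sent to the same edge.

Every edge has an endpoint whose stabilizer is conjugate to $B(\C[t])$. Let $S$ be a complementary component sent to such a vertex. If $S$ has negative Euler characteristic, it contains a pair of pants on which $\rho$ is triangular. Otherwise $S$ is an annulus whose core $\gamma$ fixes two different edges at this vertex. Up to conjugation, $\rho(\gamma)$ then lies in $B(\C)\cap uB(\C)u^{-1}$ for a non-constant unipotent $u\in B(\C[t])$. This forces its diagonal entries to be $\pm1$.
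\end{proof}

The divisor $D_a$ carries an explicit family of affine lines. Let $V$ be a local system in $D_a$, with invariant line $L\subset V|_{P_a}$. Choose a non-zero flat section $\nu$ of $\Hom(V/L,L)\subset\operatorname{End}(V)$ along $a$. Cut $V$ along $a$ and reglue it by $1+t\nu$, and call the result $V_t$. The line $L$ is still flat on $P_a$ and has the same holonomy, so $V_t\in D_a$ for all $t\in\C$. We call $t\mapsto V_t$ the \textit{twist line} through $V$.

\begin{proposition}\label{prop_crossing}
Let $a$ and $b$ be tagged arcs with distinct underlying arcs. Then $D_a\neq D_b$. If $a$ and $b$ are not compatible, the twist line through a general point of $D_a$ meets $D_b$ and is not contained in it.
\end{proposition}

\begin{proof}
Put $b$ in minimal position with the boundary curves of $P:=P_a$. If $b$ is disjoint from $P$, then $a$ and $b$ are compatible, and $D_a\neq D_b$ by Lemma \ref{lemma_coprime}. The only arc contained in $P$ is the one underlying $a$. So we may suppose that $\partial P$ cuts $b$ into pieces. These are \textit{outer} pieces, which lie outside $P$; \textit{through} pieces, which lie in $P$ and have both ends on $\partial P$; and \textit{end} pieces, which join $\partial P$ to a puncture of $P$. Let $V$ be a general point of $D_a$ and let $\chi$ be the holonomy of $L$.

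\textit{Through pieces.} Parallel transport in $V_t$ along a through piece has the form $C(1+t\nu')$, where $C$ preserves $L$ and $\nu'\in\Hom(V/L,L)$. We claim that $\nu'\neq0$. Up to sliding its ends along $\partial P$, the piece is of one of two kinds. It may cross $a$ exactly once, and then the claim is clear. Or $a$ is a loop, and the piece starts on one boundary curve $\partial_1$, crosses $a$, runs once around the other boundary curve $\partial_2$, and crosses back. Then $\nu'$ is a non-zero multiple of $(1-\chi(\partial_2)^2)\nu$. This is non-zero because $\chi(\partial_2)$ is not constant on $D_a$.

\textit{End pieces.} An end piece can be made disjoint from $a$. If the tag of $b$ at its puncture agrees with that of $a$, the selected eigenline is $L$ for all $t$. Suppose that the tags differ, and base the peripheral loop on $\partial P$ by means of the piece. This loop either crosses $a$ once, or is the product of a boundary curve with a through piece of the second kind. Its holonomy is therefore $C(1+t\nu')$ with $\nu'\neq0$. So the selected eigenline is spanned by a vector $e'+te$ with $0\neq e\in L$. In both cases, the coefficient of highest degree in $t$ spans $L$.

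\textit{Outer pieces.} At each end of an outer piece there is a line: either $L$, or the eigenline selected by $b$ at a puncture outside $P$. Parallel transport along the piece does not carry one of these lines to the other. Indeed, let $P'$ be a regular neighborhood of the piece together with the boundary curves or punctures at its ends. By minimality, $P'$ is a pair of pants in the complement of $P$. If the lines matched, $V$ would be reducible on both $P$ and $P'$. As $V$ is general in the divisor $D_a$, this contradicts Lemmas \ref{lemma_flat} and \ref{lemma_coprime}.

Now transport the two eigenvectors selected by $b$ to a common point of $b$, and let $\delta(t)$ be their determinant. It is a polynomial that vanishes exactly when $V_t\in D_b$. Let $m$ be the number of through pieces plus the number of end pieces with differing tags. Then $\deg\delta\leq m$. Each $\nu'$ has kernel and image $L$, so the coefficient of $t^m$ is a non-zero multiple of the product, over the outer pieces, of the determinants of their two lines. We have just seen that this product is non-zero. Hence $\delta$ has degree exactly $m$, and in particular $D_a\neq D_b$. Finally, $m=0$ only if $b$ is disjoint from $a$ and the tags agree at the common endpoints.
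\end{proof}

\section{Torus charts}

\subsection{The boundary of an open torus}

Let $T\subset X$ be an open subset isomorphic to $(\C^*)^n$. Since $T$ is affine, the irreducible components of $X\setminus T$ are divisors. We call them the \textit{boundary divisors} of $T$.

\begin{lemma}\label{lemma_model}
Every boundary divisor $E$ of $T$ has a dense open subset $E^\circ\cong\A^1\times(\C^*)^{n-2}$ that is disjoint from the other boundary divisors.
\end{lemma}

\begin{proof}
The valuation $\ord_E$ is non-zero on some character of $T$. Otherwise the identity of $T$ would extend to a morphism to $T$ near the generic point of $E$, and $E$ would meet $T$. So on characters $\ord_E=kv$, where $v$ is a primitive cocharacter and $k\geq1$.

By Lemma \ref{lemma_log}, the contraction of $\Omega$ with $v$ is a non-zero multiple of $\dlog y$, for some primitive character $y$ with $v(y)=0$. Complete $y$ to a basis $z,y,w_1,\dots,w_{n-2}$ of characters with $v(z)=1$ and $v(w_j)=0$. The residue of $\Omega$ along $E$ is a non-zero multiple of $\dlog y|_E$. It vanishes because $\Omega$ is regular on $X$. Hence $y$ is constant on $E$, and after rescaling we may assume that $l:=\ord_E(y-1)\geq1$.

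Up to a constant, the volume form $\Omega^r$ equals $\frac{y-1}{y}\,\eta$, where
$$\eta=\dlog z\wedge\dlog(y-1)\wedge\dlog w_1\wedge\dots\wedge\dlog w_{n-2}.$$
The form $\eta$ has at most a simple pole along $E$, whereas $\Omega^r$ has order zero. So $l=1$, and the residue of $\eta$ is non-zero. With $z':=(y-1)^k/z$, this residue is $\pm\dlog z'\wedge\dlog w_1\wedge\dots\wedge\dlog w_{n-2}$. Therefore $z',w_1,\dots,w_{n-2}$ are algebraically independent on $E$. It follows that
$$\ord_E\Big(\sum_jz^j\varphi_j(y,w)\Big)=\min_j\big(jk+\ord_{y=1}\varphi_j\big).$$
The Laurent polynomials that are regular along $E$ thus form the coordinate ring of
$$U_k:=\{(z,z',y)\in\C\times\C\times\C^*:\ zz'=(y-1)^k\}\times(\C^*)^{n-2}.$$
This ring contains $\cO(X)$, so we obtain a birational morphism $U_k\to X$.

The form $\Omega^r$ generates the canonical sheaf of $U_k$, and $U_k$ has transversal $A_{k-1}$ singularities. So $\Omega^r$ vanishes nowhere on the crepant resolution of $U_k$, and this resolution is \'etale over $X$. For $k\geq2$ it contains complete curves, which are contracted in the affine variety $X$; this is impossible. Hence $k=1$, and $U_1\to X$ is an open embedding. Its image is the disjoint union of $T$ and $E^\circ:=\{z=0\}$.
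\end{proof}

\begin{lemma}\label{lemma_unit}
Let $\cQ$ be a pants decomposition and $\varphi\in\C[x_1,\dots,x_r]$ a non-constant polynomial. Then $\varphi\circ\pi$ vanishes somewhere on $T$.
\end{lemma}

\begin{proof}
Otherwise $\varphi\circ\pi$ is a scalar multiple of a character of $T$. The Hamiltonian vector field $\xi$ of its logarithm is then translation-invariant. So $\xi$ is diagonalizable on $\cO(T)\supset\cO(X)$, with eigenvalues in a countable set $\Lambda\subset\C$.

Let $\Phi$ be a general fiber of $\pi$. By the gluing description in the proof of Proposition \ref{prop_components}, it is a torsor under the quotient of $(\C^*)^r$ by a subgroup of $\{\pm1\}^r$. Denote the gluing parameters by $\theta_i$ and write $x_i=\lambda_i+\lambda_i^{-1}$. By Goldman's theorem \cite{Goldman}, the Hamiltonian field of $\tau_{\gamma_i}$ is a non-zero universal multiple of $(\lambda_i-\lambda_i^{-1})\,\theta_i\partial/\partial\theta_i$. The function $\theta_i^2$ on $\Phi$ is therefore an eigenvector of $\xi$. Its eigenvalue is a fixed non-zero multiple of
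$$(\lambda_i-\lambda_i^{-1})\,\frac{\partial_i\varphi}{\varphi}.$$
Since $\Phi$ is closed, $\theta_i^2$ extends to an element of $\cO(X)$, so this eigenvalue belongs to $\Lambda$.

Thus the rational function $(x_i^2-4)(\partial_i\varphi/\varphi)^2$ takes countably many values on a dense open set, and is constant. As $x_i^2-4$ is not a square, $\partial_i\varphi=0$. This holds for every $i$, which is a contradiction.
\end{proof}

\subsection{Classification of the open tori}

\begin{proposition}\label{prop_boundary}
The boundary divisors of an open torus $T\subset X$ are the $D_a$, for $a$ in a set $\mathcal A$ of pairwise compatible tagged arcs.
\end{proposition}

\begin{proof}
Let $E$ be a boundary divisor. By Lemmas \ref{lemma_model} and \ref{lemma_lines}, $E^\circ$ is covered by countably many hypersurfaces of the form $\{\tau_\gamma=\pm2\}$ or $\{\kappa_P=0\}$. So $E$ is a component of one of them.

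In the second case, choose a pants decomposition containing $P$. In the first case, choose one containing $\gamma$ in which the two sides of $\gamma$ lie in different pants; this is possible because $\bS$ is not the once-punctured torus. Proposition \ref{prop_components} applies to the closure $Y$ of $\pi(E)$. If $\pi^{-1}(Y)$ were irreducible, it would equal $E$, and the equation of $Y$ would contradict Lemma \ref{lemma_unit}. Hence $E=D_a$ for a tagged arc $a$.

Suppose that $D_a$ and $D_b$ are boundary divisors and that $a$ and $b$ are not compatible. If they have the same underlying arc, then $b=\bar a$. So $D_a\cup D_b=\pi^{-1}(Y)$, and Lemma \ref{lemma_unit} is contradicted again.

Otherwise, by Proposition \ref{prop_crossing}, the twist line through a general point of $D_a$ is non-constant and meets $D_b$. The restriction of $\Omega$ to the smooth part of $D_a$ has a one-dimensional kernel. By Lemma \ref{lemma_log}(2), both the twist lines and the lines $\A^1\times\{w\}\subset D_a^\circ$ are tangent to it. The latter lines are closed in the affine variety $X$, so the general twist line is contained in one of them. It is then disjoint from $D_b$ by Lemma \ref{lemma_model}, which is a contradiction.
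\end{proof}

\begin{lemma}\label{lemma_tagged}
Let $\mathcal A$ be a set of pairwise compatible tagged arcs. There are an ideal triangulation $\Delta$ and weights $h$ associated to $c$ such that $T_{\Delta,h}$ is disjoint from $D_a$ for every $a\in\mathcal A$.
\end{lemma}

\begin{proof}
This is the passage from tagged to ordinary triangulations of \cite{FST}. Suppose that two different tags occur at a puncture $p$. By compatibility, exactly two elements $a,a'$ of $\mathcal A$ end at $p$. They have the same underlying arc, which joins $p$ to another puncture $p'$, and only one tag occurs at $p'$. Replace $a'$ by the loop based at $p'$ that closely encloses $a$.

After doing this at all such punctures, we have a family of disjoint arcs and loops with at most one tag at each puncture. Complete it to an ideal triangulation $\Delta$, and choose $h$ so that $\varepsilon_ph_p$ is the tag at $p$ whenever there is one. By (NA2), $T_{\Delta,h}$ avoids the divisors of the arcs that were kept. On $D_{a'}$, the line selected at $p'$ is an eigenline of the holonomy around $p$, so it is carried to itself along the enclosing loop. Hence $T_{\Delta,h}$ avoids $D_{a'}$ as well.
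\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1}]
By Lemma \ref{lemma_log}, a birational morphism from a torus to $X$ is an open embedding. Let $T$ be its image. Proposition \ref{prop_boundary} and Lemma \ref{lemma_tagged} give an inclusion $T_{\Delta,h}\subset T$. A morphism between tori is a group homomorphism followed by a translation, so it is an isomorphism as soon as it is birational. Thus $T=T_{\Delta,h}$, which proves (1).

Let $\mathcal A$ be a tagged triangulation, and let $T_{\Delta,h}$ be given by Lemma \ref{lemma_tagged}. The tagged arcs of its boundary divisors form a compatible set containing $\mathcal A$, hence equal to $\mathcal A$. So $X\setminus\bigcup_{a\in\mathcal A}D_a$ is an open torus. It determines $\mathcal A$, because the divisors $D_a$ are irreducible and pairwise distinct.

Conversely, let $T$ be an open torus, and complete its set of tagged arcs to a tagged triangulation. The torus of this tagged triangulation is contained in $T$, and so is equal to $T$. This proves (2).
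\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary1}]
By \cite[Proposition 7.10]{FST}, the flip graph of tagged triangulations is connected if $s\geq2$. If $s=1$ it has two components, one for each tag at the puncture, and no tagged arc occurs in both. The corollary now follows from Theorem \ref{theorem1}(2).
\end{proof}

\subsection{The degree of a dominant morphism from a torus}

Fix an open torus $T_0=T_{\Delta,h}$. For a torus $T$, let $\vol_T$ be the wedge product of the logarithmic differentials of a basis of characters. It is well defined up to sign.

We use two facts about the space $\ML$ of compactly supported measured laminations. We write $I$ for the geometric intersection number.
\begin{enumerate}
\item[(ML1)] Shear coordinates give a piecewise linear homeomorphism $\ML\cong\Hom(\E_\Delta,\R)$. They can be normalized so that $I(u,\gamma)=\max_\sigma u(k_\sigma)$ for every curve $\gamma$, the maximum being taken over the admissible states \cite{FG06,FG07}.
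\item[(ML2)] Almost every $u\in\ML$ is filling and uniquely ergodic. For such a $u$, the equality $I(u,u')=0$ implies $u'\in\R_{\geq0}u$ \cite{Masur,Kerckhoff}.
\end{enumerate}
If the $h_p$ are algebraically independent over $\Q$, no cancellation occurs in \eqref{eq_statesum} when we set $H_p=h_p$. In that case (ML1) reads $\deg_u(\tau_\gamma)=I(u,\gamma)$.

\begin{proposition}\label{prop_degree}
Suppose that the $h_p$ are algebraically independent over $\Q$. Let $f:T\to X$ be a dominant morphism from an $n$-dimensional torus. Then $f^*\vol_{T_0}=\pm\deg(f)\,\vol_T$.
\end{proposition}

\begin{proof}
By Lemma \ref{lemma_log}, $f^*\vol_{T_0}=\pm d\,\vol_T$ for some $d>0$. Let $M$ be the character lattice of $T$, and let $y_1,\dots,y_n$ be a basis of characters of $T_0$. The functions $v\mapsto\deg_v(f^*y_i)$ define a continuous, positively homogeneous, piecewise linear map
$$F:\Hom(M,\R)\to\Hom(\E_\Delta,\R)=\ML .$$

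\textit{Step 1: $\deg f=d\cdot|F^{-1}(u)|$ for every irrational $u$.} Let $v$ be irrational, and let $x^{m_i}$ be the leading monomials of the $f^*y_i$. Comparing the terms of degree zero in the two volume forms gives $\det(m_1,\dots,m_n)=\pm d$. Thus $F$ has determinant $\pm d$ on each of its cones of linearity. Moreover $F(v)$ is irrational, and $\deg_v$ is an extension of $\deg_{F(v)}$ with ramification index $d$.

Conversely, take any extension to $\C(T)$ of the valuation $\deg_u$, with $u$ irrational. It is induced by an embedding of $\C(T)$ into the algebraically closed field of Hahn series in the $y_i$ with rational exponents. The derivations $y_i\partial/\partial y_i$ act termwise on this field. The same comparison of volume forms then shows that the leading exponents of a basis of $M$ are linearly independent. So the extension is $\deg_v$ for an irrational $v\in F^{-1}(u)$. All residue fields equal $\C$, so the degree of $f$ is the sum of the ramification indices. This proves Step 1.

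It follows that $F$ is surjective, that $F^{-1}(0)=\{0\}$, and that the preimage of a ray is a finite union of rays. For every curve $\gamma$ we have
\begin{equation}\label{eq_convex}
I(F(v),\gamma)=\deg_v(f^*\tau_\gamma),
\end{equation}
first for irrational $v$ and then for all $v$ by continuity. Since $f^*\tau_\gamma$ is a Laurent polynomial, the right-hand side is a convex function of $v$.

\textit{Step 2: $\deg f=d$.} Suppose not. Take an irrational $u$ satisfying (ML2), and two distinct points $v,v'$ of $F^{-1}(u)$. For $w$ in the segment $[v,v']$, convexity gives $I(F(w),\gamma)\leq I(u,\gamma)$ for all curves $\gamma$. Weighted curves are dense in $\ML$, so $I(F(w),u)\leq I(u,u)=0$. Hence $F(w)\in\R_{\geq0}u$. The segment is therefore contained in finitely many rays, so $v'$ is a multiple of $v$. By homogeneity it is a negative multiple.

We conclude that $F(-v)\in\R_{>0}F(v)$ for almost every $v$, and then for every $v\neq0$ by continuity. For a curve $\gamma$, set
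$$Z_\gamma:=\{v:I(F(v),\gamma)=0\}.$$
This set is symmetric, and by \eqref{eq_convex} it is a convex cone. So it is a linear subspace. Its image under $F$ is $\{u:I(u,\gamma)=0\}$, which has dimension $n-1$, so $\dim Z_\gamma\geq n-1$. If $\alpha$ and $\beta$ are two curves that together fill the surface, then $Z_\alpha\cap Z_\beta=\{0\}$. This gives $n\leq2$, contrary to our assumption.
\end{proof}

\section{Classification of the quantum traces}

\subsection{Roots of unity}

In this subsection $\omega$ is a root of unity of odd order $N>1$. We assume that the coloring associated to $h^N=(h_p^N)_p$ is non-resonant, and let $X$ be its character variety. Let $\Ch_N$ be the Chebyshev polynomial defined by $\Ch_N(x+x^{-1})=x^N+x^{-N}$. We use the following results.
\begin{enumerate}
\item[(Q1)] \cite{BW16} The assignment $\gamma\mapsto\Ch_N(\gamma)$ defines a morphism $j$ from $\cO(X)=\cS_{+1}(\bS,h^N)$ to the center of $\cS_\omega(\bS,h)$. It satisfies $\Tr_\omega^{\Delta,h}\circ j=\mathrm{Fr}\circ\Tr_{+1}^{\Delta,h^N}$, where $\mathrm{Fr}([k])=[Nk]$ identifies $\cO(T_{\Delta,h^N})$ with the center of $\cZ_\omega(\Delta,h)$.
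\item[(Q2)] \cite{FKL} The skein algebra is Azumaya over the smooth locus of each relative character variety. As $X$ is smooth, $\cS_\omega(\bS,h)$ is an Azumaya algebra of degree $N^r$ over $j(\cO(X))$.
\item[(Q3)] \cite{DP} A quantum torus at a root of unity is Azumaya over its center, which is the algebra of functions on a torus. If $\E$ has rank $n$ and $N$ is prime to $2\Pf(\E)$, the center of $\cT_\omega(\E)$ is spanned by the $[Nk]$, and the degree is $N^r$.
\end{enumerate}

\begin{lemma}\label{lemma_center}
Let $\cT=\cT_\omega(\E)$ be a quantum torus of degree $N^r$ with center $\cO(T)$, and let $\phi:\cS_\omega(\bS,h)\to\cT$ be an algebra morphism. Then $\phi$ sends the center into the center, and so defines a morphism $f:T\to X$. If $f$ is birational, then $\phi$ is a quantum trace.
\end{lemma}

\begin{proof}
The simple modules of both algebras have dimension $N^r$. So each simple $\cT$-module remains simple on restriction, and the image of a central element acts on it by a scalar. Since the simple modules separate the elements of $\cT$, this image is central. The induced map
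$$\cS_\omega(\bS,h)\otimes_{\cO(X)}\cO(T)\to\cT$$
is a morphism between Azumaya algebras of the same degree over $\cO(T)$, hence an isomorphism.

If $f$ is birational, Theorem \ref{theorem1} identifies it with $\NA_{\Delta,h'^N}$, for some $\Delta$ and some $h'$ with $h'_p=h_p^{\pm1}$. Applying the preceding paragraph to $\Tr_\omega^{\Delta,h'}$ and using (Q1), we see that the same tensor product is isomorphic to $\cZ_\omega(\Delta,h')$. Comparing the two isomorphisms gives $\phi=\psi\circ\Tr_\omega^{\Delta,h'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem2}]
The two division algebras of fractions have the same degree and the same center. So the quantum torus has degree $N^r$ and the morphism $f$ is birational. Lemma \ref{lemma_center} applies.
\end{proof}

\subsection{Generic parameters}

\begin{proof}[Proof of Theorem \ref{theorem3}]
By \cite{Bullock}, there is a finite set $\Gamma$ of curves which, together with the peripheral loops, generates the skein algebra over $\Z[\omega^{\pm1}]$. We enlarge $\Gamma$ so that it fills the surface. Let $R\subset\C$ be a finitely generated algebra over $R_0:=\overline\Q[\omega^{\pm1},h_p^{\pm1}]$ containing the coefficients of the $\phi(\gamma)$, $\gamma\in\Gamma$. Then $\phi$ is defined over $R$. After inverting an element, we may assume that $R$ is smooth over $R_0$.

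For every sufficiently large prime $N$, choose a primitive $N$-th root of unity $\zeta$ and a $\overline\Q$-algebra morphism $\xi:R\to\C$ whose kernel is a minimal prime over $(\omega-\zeta)$. Such a prime exists because $\Spec R\to\Spec R_0$ is dominant. By flatness, the numbers $\xi(h_p)$ are still algebraically independent. Specializing $\phi$ along $\xi$ gives a morphism $\phi_\xi$ to which Lemma \ref{lemma_center} applies. We obtain $f_\xi:T\to X$, where $T$ has character lattice $\E$ and $X$ is associated to $\xi(h)^N$.

\textit{Step 1: the morphism $f_\xi$ is Poisson.} By smoothness, $\xi$ lifts to a morphism $R\to\C[\epsilon]/(\epsilon^2)$ with $\omega\mapsto\zeta(1+\epsilon)$ and $h_p\mapsto\xi(h_p)$. This gives flat first-order deformations of the skein algebra and of the quantum tori, to which $\phi_\xi$ and the quantum traces extend.

For two elements $a,b$ that are central at $\epsilon=0$, the commutator of arbitrary lifts has the form $\epsilon\{a,b\}$, and $\{a,b\}$ does not depend on the lifts. In a quantum torus, $\{[Nk],[Nl]\}=2N^2(k,l)[Nk+Nl]$. A quantum trace is injective, because its source is Azumaya and it is injective on the center. So by (Q1) and (NA1), the bracket on $\cO(X)$ is $2N^2$ times the Poisson bracket of $\Omega$. As $\phi_\xi$ preserves these brackets, $f_\xi$ is Poisson for the symplectic structure that the form of $\E$ defines on $T$.

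It follows that $f_\xi$ is \'etale and symplectic. Taking top exterior powers and applying Proposition \ref{prop_degree}, we get
$$\deg f_\xi=\Pf(\E_\Delta)/\Pf(\E).$$
This proves the divisibility. Assume from now on that the two Pfaffians are equal. Then $f_\xi$ is birational, and Lemma \ref{lemma_center} gives
$$\phi_\xi=\psi_\xi\circ\Tr_\zeta^{\Delta_\xi,\,\xi(h)'},$$
where the prime denotes a choice of inversions. The units of a quantum torus are the non-zero multiples of monomials. So $\psi_\xi([k])=\chi_\xi(k)[\iota_\xi k]$ for an isomorphism of lattices $\iota_\xi:\E_{\Delta_\xi}\to\E$ and scalars $\chi_\xi(k)$. The map $\iota_\xi$ preserves the forms because $f_\xi$ is Poisson, and consequently $\chi_\xi$ is a character.

\textit{Step 2: only finitely many pairs $(\Delta_\xi,\iota_\xi)$ occur.} Let $\Pi\subset\E\otimes\R$ be a bounded convex set that contains $0$ and the exponents of all the $\phi(\gamma)$, $\gamma\in\Gamma$. The exponents of $\phi_\xi(\Ch_N(\gamma))$ lie in $N\Pi$. By (Q1), $\iota_\xi$ therefore sends into $\Pi$ the classes $\bar k_\sigma\in\E_{\Delta_\xi}$ of all the admissible states of $\gamma$. Here we use that no cancellation occurs in \eqref{eq_statesum}, the $\xi(h_p)$ being algebraically independent. In particular, the number of distinct classes $\bar k_\sigma$ is at most $C:=|\Pi\cap\E|$.

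As $\gamma$ is not peripheral, it turns both left and right. So we can pass from the state with all signs $-$ to the state with all signs $+$ through admissible states, changing one sign at a time. Each step adds twice an edge to $k_\sigma$. The path runs from $-k_\gamma$ to $k_\gamma$, where $k_\gamma$ is the vector of intersection numbers of $\gamma$ with the edges. Since it visits at most $C$ classes, $2\bar k_\gamma$ is a sum of at most $C$ classes of doubled edges.

For a given triangulation, $\bar k_\gamma$ determines the curve $\gamma$. Indeed, two curves with the same class have the same intersection numbers after peripheral loops are added to each of them. There are also only finitely many triangulations up to homeomorphism. Hence the intersection number of $\gamma$ with $\Delta_\xi$ is bounded in terms of $C$ and $\bS$. As $\Gamma$ fills the surface, finitely many $\Delta_\xi$ occur.

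For each of them, the classes $\bar k_\sigma$ with $\gamma\in\Gamma$ span $\E_{\Delta_\xi}\otimes\Q$, because $\Gamma$ generates $\cO(X)$ and $\NA$ is dominant. Their images lie in $\Pi$, so finitely many $\iota_\xi$ occur.

\textit{Step 3: conclusion.} For infinitely many $N$, we thus get the same triangulation $\Delta$, the same isomorphism $\iota$ and the same inversions $h'$. For a character $\chi$ of $\E_\Delta$, let $\psi_\chi([k]):=\chi(k)[\iota k]$. Consider the points of $\Spec R$ over which there exists a $\chi$ with
$$\phi(\gamma)=\psi_\chi\big(\Tr_\omega^{\Delta,h'}(\gamma)\big)\qquad\text{for all }\gamma\in\Gamma .$$
By Chevalley's theorem they form a constructible set. It contains the generic points of infinitely many distinct divisors, so it contains the generic point of $\Spec R$. Hence there is such a character for the given inclusion $R\subset\C$. The map $\psi_\chi$ is an isomorphism of algebras, and $\phi=\psi_\chi\circ\Tr_\omega^{\Delta,h'}$.
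\end{proof}

\section{Towards larger quantum tori}

Our results do not cover resonant colorings, surfaces with boundary, unpunctured surfaces, or the two surfaces with $n=2$. For the last two, the arguments break down at Lemma \ref{lemma_coprime} or Proposition \ref{prop_boundary}, and at the end of the proof of Proposition \ref{prop_degree}.

We have also not classified the morphisms of Theorem \ref{theorem3} with $\Pf(\E)<\Pf(\E_\Delta)$. They correspond to dominant morphisms of degree greater than one from a torus to $X$. Composing a non-abelianization map with an isogeny gives examples. The following statement would show that the topology of the surface is still visible in every such map.

\begin{conjecture}
Let $c$ be non-resonant, and let $f:T\to X$ be a dominant morphism from an algebraic torus. There is a tagged arc $a$ such that $f(T)\cap D_a=\emptyset$.
\end{conjecture}

Theorem \ref{theorem1} proves this when $f$ is birational. The difficulty in general is that $f$ may omit some of the sheets over $D_a$ and keep the others, so that Lemma \ref{lemma_unit} no longer applies.

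\begin{thebibliography}{ACD+}

\bibitem[ACD+]{X7} S. Arthamonov, L. Chekhov, P. Di Francesco, R. Kedem, G. Schrader, A. Shapiro and M. Shapiro, \emph{Cluster structure on genus 2 spherical DAHA: seven-colored flower}, arXiv:2402.16074.

\bibitem[BK]{BK} A. Belov-Kanel and M. Kontsevich, \emph{The Jacobian conjecture is stably equivalent to the Dixmier conjecture}, Mosc. Math. J. 7 (2007).

\bibitem[BKL]{BKL} W. Bloomquist, H. Karuo and T. L\^e, \emph{Degenerations of skein algebras and quantum traces}, arXiv:2308.16702.

\bibitem[BW11]{BW11} F. Bonahon and H. Wong, \emph{Quantum traces for representations of surface groups in $\SL_2(\C)$}, Geom. Topol. 15 (2011).

\bibitem[BW16]{BW16} F. Bonahon and H. Wong, \emph{Representations of the Kauffman bracket skein algebra I: invariants and miraculous cancellations}, Invent. Math. 204 (2016).

\bibitem[BW17]{BW17} F. Bonahon and H. Wong, \emph{Representations of the Kauffman bracket skein algebra II: punctured surfaces}, Algebr. Geom. Topol. 17 (2017).

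\bibitem[Bu]{Bullock} D. Bullock, \emph{A finite set of generators for the Kauffman bracket skein algebra}, Math. Z. 231 (1999).

\bibitem[CS]{CS} M. Culler and P. Shalen, \emph{Varieties of group representations and splittings of 3-manifolds}, Ann. of Math. 117 (1983).

\bibitem[DL]{DL} J. Diller and J.-L. Lin, \emph{Rational surface maps with invariant meromorphic two-forms}, Math. Ann. 364 (2016).

\bibitem[DP]{DP} C. De Concini and C. Procesi, \emph{Quantum groups}, in Lecture Notes in Math. 1565, Springer, 1993.

\bibitem[DS]{DS} R. Detcherry and R. Santharoubane, \emph{An embedding of skein algebras of surfaces into localized quantum tori from Dehn--Thurston coordinates}, Geom. Topol. 29 (2025).

\bibitem[FG06]{FG06} V. Fock and A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

\bibitem[FG07]{FG07} V. Fock and A. Goncharov, \emph{Dual Teichm\"uller and lamination spaces}, in Handbook of Teichm\"uller theory I, EMS, 2007.

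\bibitem[FKL]{FKL} C. Frohman, J. Kania-Bartoszynska and T. L\^e, \emph{Sliced skein algebras and geometric Kauffman bracket}, Adv. Math. (2025).

\bibitem[FST]{FST} S. Fomin, M. Shapiro and D. Thurston, \emph{Cluster algebras and triangulated surfaces. Part I: Cluster complexes}, Acta Math. 201 (2008).

\bibitem[GHK]{GHK} M. Gross, P. Hacking and S. Keel, \emph{Birational geometry of cluster algebras}, Algebr. Geom. 2 (2015).

\bibitem[GMN]{GMN} D. Gaiotto, G. Moore and A. Neitzke, \emph{Spectral networks}, Ann. Henri Poincar\'e 14 (2013).

\bibitem[Go]{Goldman} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

\bibitem[HK]{HK} P. Hacking and S. Keel, \emph{Mirror symmetry and cluster algebras}, Proceedings of the ICM, Rio de Janeiro, 2018.

\bibitem[HN]{HN} L. Hollands and A. Neitzke, \emph{Spectral networks and Fenchel--Nielsen coordinates}, Lett. Math. Phys. 106 (2016).

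\bibitem[Ke]{Kerckhoff} S. Kerckhoff, \emph{Simplicial systems for interval exchange maps and measured foliations}, Ergodic Theory Dynam. Systems 5 (1985).

\bibitem[KQ]{KQ} J. Korinman and A. Quesney, \emph{The quantum trace as a quantum non-abelianization map}, arXiv:1907.01177.

\bibitem[Ma]{Masur} H. Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. 115 (1982).

\bibitem[MS]{MS} J. March\'e and C.-L. Simon, \emph{Valuations on the character variety: Newton polytopes and residual Poisson bracket}, arXiv:2104.04340.

\bibitem[Se]{Serre} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem[Ts]{Tsuchimoto} Y. Tsuchimoto, \emph{Endomorphisms of Weyl algebra and $p$-curvatures}, Osaka J. Math. 42 (2005).

\bibitem[Wh]{Whang} J. P. Whang, \emph{Nonlinear descent on moduli of local systems}, Israel J. Math. 240 (2020).

\bibitem[Zh]{Zhou} Y. Zhou, \emph{Cluster structures and subfans in scattering diagrams}, SIGMA 16 (2020).

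\end{thebibliography}

\end{document}
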